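# The Oberwolfach problem in dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Oberwolfach problem asks for a decomposition of the complete graph into copies of a given 2-factor. After solving it for large orders, Glock, Joos, Kim, Kühn and Osthus conjectured in 2018 that the complete graph can be replaced by any $n$-vertex regular graph of even degree at least $(3/4+o(1))n$. Our main result is a proof of this conjecture, in a stronger form that allows the 2-factors to differ. We also answer two accompanying questions of theirs. For bipartite 2-factors, $3/4$ can be lowered to $2/3$. For every $k\ge3$, the degree threshold for decomposing a regular graph into $K_k$-factors equals the threshold for approximately decomposing it into copies of $K_k$. The constants $3/4$ and $2/3$ are best possible. The proof builds an absorber from zero-sum configurations, as Bowtell and Keevash do for the $n$-queens problem, and combines it with an approximate decomposition theorem of Condon, Kim, Kühn and Osthus. The value $3/4$ relies on the recent proof of Nash-Williams' conjecture by Delcourt and Postle.

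# 1. Introduction

## 1.1 The Oberwolfach problem

A graph $G$ *decomposes* into $F_1,\dots,F_t$ if its edge set can be partitioned into copies of $F_1,\dots,F_t$. Decompositions into spanning graphs go back to the nineteenth century, when Kirkman asked about triangle factors and Walecki treated Hamilton cycles. In 1967 Ringel posed the common generalisation now called the Oberwolfach problem: for which 2-regular graphs $F$ on $n$ vertices, with $n$ odd, does $K_n$ decompose into copies of $F$? Glock, Joos, Kim, Kühn and Osthus [11] showed that every $F$ works when $n$ is large. Keevash and Staden [16] extended this to arbitrary lists of 2-factors in dense typical (that is, strongly quasirandom) regular graphs.

A second line of research replaces $K_n$ by a graph of large minimum degree. Nash-Williams conjectured in 1970 that every large graph with minimum degree at least $3n/4$, even degrees, and number of edges divisible by 3 decomposes into triangles. Barber, Kühn, Lo and Osthus [1] reduced the asymptotic form of this to its fractional version. Delcourt and Postle proved the fractional version with $0.828$ in place of $3/4$ in [7], and the full conjecture in the 2026 preprint [9]. The following conjecture joins the two problems. It is restated in [9, Conjecture 3.9].

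**Conjecture 1.1** (Glock, Joos, Kim, Kühn, Osthus [11, Conjecture 1.5]). *If $G$ is a regular $n$-vertex graph of even degree at least $3n/4+o(n)$, then $G$ decomposes into copies of any given 2-regular $n$-vertex graph.*

It is noted in [11] that the method used there works for degree at least $(1-\varepsilon_0)n$, with $\varepsilon_0$ a small constant. Hamilton cycles are covered by the theorem of Csaba, Kühn, Lo, Osthus and Treglown [6]. For general 2-factors, a theorem of Condon, Kim, Kühn and Osthus [5], combined with [9], gives a packing that covers all but $o(n^2)$ edges. As far as we know, the exact statement was open even for triangle factors. We prove the conjecture, together with the suggestion in [11] that $2/3$ might suffice when all cycles are even.

**Theorem 1.2.** *Let $\varepsilon>0$ and let $n$ be sufficiently large. Let $G$ be a $2t$-regular graph and $F_1,\dots,F_t$ be 2-regular graphs, all on $n$ vertices. Then $G$ decomposes into $F_1,\dots,F_t$ if either*

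1. *$2t\ge(3/4+\varepsilon)n$, or*
2. *$2t\ge(2/3+\varepsilon)n$ and every $F_i$ is bipartite.*

*Neither $3/4$ nor $2/3$ can be replaced by a smaller constant.*

## 1.2 Resolvable clique decompositions

The authors of [11] also ask for the threshold for decompositions into $K_k$-factors. Following [5], let $\delta_k$ be the infimum of all $\delta\ge1/2$ such that every regular $n$-vertex graph of degree at least $\delta n$ has edge-disjoint copies of $K_k$ covering all but $o(n^2)$ edges. Trivially $\delta_2=1/2$.

**Theorem 1.3.** *Let $k\ge3$ and $\varepsilon>0$, and let $n$ be a sufficiently large multiple of $k$. Every $d$-regular $n$-vertex graph with $d\ge(\delta_k+\varepsilon)n$ and $(k-1)\mid d$ decomposes into $K_k$-factors. The constant $\delta_k$ is best possible.*

For the related problem of decomposing dense regular hypergraphs into perfect matchings, see the recent work of Cheng, Glock and Lane [4].

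Both theorems follow from one statement. Call a graph *$(k,\Delta)$-admissible* if it is regular of positive degree, it is $k$-colourable, and each component is a cycle or has at most $\Delta$ vertices.

**Theorem 1.4.** *Let $k\ge2$, $\Delta\ge3$ and $\varepsilon>0$, and let $n$ be sufficiently large. Let $G$ be a $d$-regular $n$-vertex graph with*
$$d\ge\Big(\max\Big\{\delta_k,\frac{k}{k+1}\Big\}+\varepsilon\Big)n.$$
*If $F_1,\dots,F_t$ are $(k,\Delta)$-admissible $n$-vertex graphs whose degrees sum to $d$, then $G$ decomposes into $F_1,\dots,F_t$.*

The preprint [9] is used only for the inequality $\delta_3\le3/4$, and so only for Theorem 1.2(1). Using [7] instead gives that statement with $0.828$ in place of $3/4$.

## 1.3 Strategy overview

Our absorber resembles that of Bowtell and Keevash [3] for the toroidal $n$-queens problem, which develops ideas of Keevash [15]. They confine the leave (the part left uncovered) to a small region and regard it as a vector in a lattice. Local relations push this vector onto a core so small that the lattice invariants force it to vanish. Overlapping zero-sum configurations, which they call cascades, then turn the integral solution into a real one.

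We adopt the lattice viewpoint for signed graphs with all degrees zero. Our small region is a sparse graph $X\subseteq G$, consisting mainly of the edges that are short in a random ordering of the vertices. There are three difficulties.

- Our blocks are spanning graphs, so a zero-sum configuration must move a few edges while preserving the isomorphism type of every block. We permute vertices in several blocks at once, so that the unwanted changes cancel.
- The configurations must exist in a graph where only $k+1$ vertices at a time are sure to have a common neighbour.
- The graph $X$ has order $n^2$ edges, so we can afford only a bounded number of configurations per edge. We therefore push the leave down only modulo 2, and cancel the even remainder by flows in expanders.

Several other ideas are borrowed. Absorbing all suitable subgraphs of a reserve at linear cost is the aim of the refined absorption of Delcourt and Postle [8]. Transferring a graph to a new copy of itself is modelled on the transformers of [1]. Embedding gadgets as blow-ups of degenerate graphs follows Glock, Kühn, Lo, Montgomery and Osthus [12]. Our expanders play a role similar to Montgomery's robust templates [17].

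### 1.3.1 Organisation

Section 2 collects notation and quoted results. Section 3 constructs the zero-sum configurations, and Section 4 assembles them into the absorber. Section 5 shows how to extend small pieces to spanning graphs and proves Theorem 1.4. In Section 6 we deduce Theorems 1.2 and 1.3 and give some open problems.

# 2. Definitions, notation and preliminaries

We identify a graph with its edge set and write $[n]=\{1,\dots,n\}$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$. Throughout Sections 2–5 we fix $k\ge2$ and $\Delta\ge3$, and *admissible* means $(k,\Delta)$-admissible.

Write $\mathbf 1_S$ for the indicator vector of a set $S$. For an integer vector $z$ indexed by pairs of vertices, its *shadow* is $\partial z=\sum_e z(e)\mathbf 1_e$. In particular, for a graph $L$ the shadow $\partial L$ is its degree vector.

## 2.1 Embedding and packing results

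An $n$-vertex graph is *$\eta$-separable* if deleting at most $\eta n$ vertices leaves components of order at most $\eta n$. It has *bandwidth* at most $b$ if its vertices can be ordered so that adjacent vertices are at most $b$ apart. Admissible graphs have maximum degree and bandwidth at most $\Delta$, and are $\eta$-separable for any fixed $\eta>0$ and large $n$.

**Theorem 2.1** (Condon, Kim, Kühn, Osthus [5]). *For $0<\nu<1$ and $\delta_k<\delta\le1$ there are $\xi,\eta>0$ such that the following holds for large $n$. Let $G$ be an $n$-vertex graph with all degrees $(\delta\pm\xi)n$. Any collection of $k$-colourable $\eta$-separable $n$-vertex graphs of maximum degree at most $\Delta$, with at most $(1-\nu)e(G)$ edges in total, has edge-disjoint copies in $G$.*

By compactness, the constants can be chosen uniformly for $\delta$ in any closed subinterval of $(\delta_k,1]$.

**Theorem 2.2** (Böttcher, Schacht, Taraz [2]). *For $\gamma>0$ there is $\eta>0$ such that, for large $N$, every $N$-vertex graph of minimum degree at least $(1-1/k+\gamma)N$ contains every $k$-colourable graph with at most $N$ vertices, maximum degree at most $\Delta$ and bandwidth at most $\eta N$.*

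We also use Ore's theorem that in an $N$-vertex graph of minimum degree greater than $N/2$, any two vertices are the ends of a Hamilton path.

## 2.2 Rooted embeddings and flows

Let $J$ be a graph with a specified independent set of *roots*. We call $J$ *tame* if $V(J)$ has an ordered partition into independent classes such that the roots come first, as singleton classes, and every other class sends edges to at most $k+1$ earlier classes.

**Lemma 2.3.** *Let $1/n\ll\mu,1/C$, and let $J$ be tame with at most $C$ vertices. Let $\Gamma$ be an $n$-vertex graph and $W\subseteq V(\Gamma)$. Suppose that every set of at most $k+1$ vertices of $\Gamma$ has at least $\mu n$ common neighbours in $W$. Then every injection of the roots into $V(\Gamma)$ extends to an embedding of $J$ in $\Gamma$ with all other vertices in $W$.*

*Proof.* Suppose there are $m$ non-root classes. Contract each of them to a vertex. Choosing images in order gives at least $(\mu n/2)^m$ embeddings of the contracted graph that extend the given injection and put the other vertices in $W$. For some partition $W=W_1\cup\dots\cup W_m$, at least an $m^{-m}$ proportion of these put the $i$th class in $W_i$ for all $i$. They form an $m$-partite $m$-uniform hypergraph with $\Omega(n^m)$ edges. By a theorem of Erdős [10], it contains a complete $m$-partite subhypergraph with parts of size $C$. Map each class injectively into the corresponding part. ∎

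**Lemma 2.4.** *There is an absolute constant $C_0$ such that every finite set $S$ carries a directed multigraph of maximum total degree at most $C_0$ with the following property. Every $y:S\to\{-2,\dots,2\}$ with sum zero is the indegree minus the outdegree of some set of arcs.*

*Proof.* Take a bounded-degree expander on $S$ (see [14]). Repeat its edges a bounded number of times, so that every $U\subseteq S$ has at least $2\min\{|U|,|S\setminus U|\}$ edges leaving it. Replace each edge by two opposite arcs of capacity 1. Since $|\sum_{v\in U}y(v)|\le2\min\{|U|,|S\setminus U|\}$, the integral max-flow min-cut theorem gives the required arcs. ∎

# 3. Zero-sum configurations

## 3.1 Overview

In this section and the next, fix a $k$-colourable graph $H$ with at most $\Delta$ vertices, and a vertex $w$ of $H$ with neighbours $w_1,\dots,w_r$, where $r\ge1$. The image of $w$ in a copy of $H$ is its *centre*. Later $H$ will be either a component of many of the $F_i$, or a three-vertex path with $w$ in the middle.

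A *row* is a collection of vertex-disjoint copies of $H$. A *setting* of a row is obtained by permuting the centres among the copies and keeping all other vertices fixed. If a row lies in a copy of an $r$-regular graph $F$, then all edges at its centres belong to the row. Changing the setting therefore gives another copy of $F$, and affects no edge outside the row.

**Definition 3.1.** Let $Y$ be a graph and $b$ the degree vector of some subgraph of $Y$. A *selector* for $(Y,b)$ consists of a collection of rows and a graph $P$, edge-disjoint from $Y$, with the following property. For every $L\subseteq Y$ with $\partial L=b$, the rows can be set so that their copies of $H$ decompose $P\cup L$.

Different rows may share vertices. The difference between two such decompositions is a zero-sum configuration: it cancels on $P$ and has zero shadow.

## 3.2 Bipartite selectors

**Lemma 3.2.** *If $Y$ is bipartite with parts $A$ and $B$, then $(Y,b)$ has a selector such that $P$ has no edge inside $A\cup B$. Moreover, the vertices outside $A\cup B$ can be partitioned into $N_1,\dots,N_k$ so that $A\cup N_1,\ B\cup N_2,\ N_3,\dots,N_k$ are independent in $P$.*

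*Proof.* We first reduce to perfect matchings. Fix $L_0\subseteq Y$ with $\partial L_0=b$, on vertex set $A\cup B$, and let $D=\max\{1,\Delta(L_0)\}$. Then $L_0$ is an induced subgraph of a $D$-regular bipartite graph. To see this, repeatedly take two copies with the sides exchanged, and join each vertex of degree below $D$ to its twin. Adding a disjoint $D$-regular bipartite graph, we may assume that both parts have size $q$, for a prime $q>r$. Write the parts as
$$\{a_j:j\in\mathbb Z_q\}\supseteq A,\qquad \{x_j:j\in\mathbb Z_q\}\supseteq B,$$
and let $P_0$ be this graph with the edges of $L_0$ removed. For every $L\subseteq Y$ with $\partial L=b$, the graph $P_0\cup L$ is $D$-regular and bipartite. By König's theorem it is a union of $D$ perfect matchings.

Next we build rows that can cover any one perfect matching $\{a_jx_{\pi(j)}\}$, together with a graph that does not depend on the permutation $\pi$. Take new vertices $y_{s,l}$ for $(s,l)\in[r]\times\mathbb Z_q$ other than $(1,0)$. For $(i,j)\in\mathbb Z_q^2$ define a copy $H_{ij}$ of $H$ as follows.

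- Its centre is $x_j$.
- The image of $w_s$ is $y_{s,j-si}$, except that the image of $w_1$ is $a_j$ when $i=j$.
- All other vertices are new and belong to this copy only.

For each $i$, the copies $H_{ij}$ with $j\in\mathbb Z_q$ are vertex-disjoint, so they form a row. Given $\pi$, move the centre of $H_{ij}$ to $x_{\pi(j)}$ for all $i,j$.

As $s$ is invertible modulo $q$, the vertex $y_{s,l}$ lies in exactly one $H_{ij}$ for each $j$. So the edges at centres are the edges $a_jx_{\pi(j)}$ and all the edges $y_{s,l}x_j$, each covered once. The other edges do not depend on $\pi$. They are also covered only once, because two copies share at most one vertex that is not a centre: the values of $j-si$ for two different $s$ determine $(i,j)$.

Use $D$ such arrays, with disjoint sets of new vertices, one for each perfect matching. Let $P$ consist of $P_0$ and all edges of the arrays other than the matchings. Each of the latter edges contains a new vertex of its own array, so no edge is repeated and we have a selector.

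Finally, take a proper $k$-colouring of $H$ in which $w_1$ has colour 1 and $w$ has colour 2. Give each $a_j$ colour 1, each $x_j$ colour 2, and every other vertex the colour of the vertex of $H$ that it represents. This defines $N_1,\dots,N_k$. ∎

## 3.3 Cascades

The selectors of Lemma 3.2 can require many vertices of $Y$ to have a common neighbour. We now combine them so as to remove both this requirement and the assumption that $Y$ is bipartite.

**Lemma 3.3.** *Every pair $(Y,b)$ has a selector whose graph $P$ is tame with root set $V(Y)$. Its numbers of vertices and rows are bounded in terms of $|V(Y)|$, $k$ and $\Delta$.*

*Proof.* We may assume that $Y$ has no isolated vertices. All $L\subseteq Y$ with $\partial L=b$ have the same number $m$ of edges. Fix an order of the two ends of each edge of $Y$. Introduce new vertices

- $u^*$ for each $u\in V(Y)$;
- $u_e,v_e,s_e,s'_e,z_e,z'_e$ for each edge $e=uv$ of $Y$;
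- $g_j,g'_j$ for each $j\in[m]$.

For $e=uv$, form the 8-cycle
$$(p_0,\dots,p_7)=(u,\ v,\ v_e,\ v^*,\ s'_e,\ s_e,\ u^*,\ u_e).$$
Join $z_e$ to $p_0,p_2,p_4$ and $z'_e$ to $p_4,p_6,p_0$. Also add all edges $s_eg_j$ and $s'_eg'_j$. Let $P_1$ be the graph of new edges.

We cover $P_1\cup L$ in four stages, using selectors from Lemma 3.2 with disjoint sets of additional vertices. In each application we must check that the degree vector to be covered does not depend on $L$.

*Stage 1.* The vertices $z_e,z'_e$ divide the disc bounded by the 8-cycle into five quadrilaterals:
$$p_0p_1p_2z_e,\quad p_2p_3p_4z_e,\quad p_4p_5p_6z'_e,\quad p_6p_7p_0z'_e,\quad p_0z_ep_4z'_e.$$
Take a selector for each, with all degrees 1. In the cyclic orders displayed, each interior edge is traversed once in each direction. In all five quadrilaterals, choose the two edges leaving $\{p_0,p_2,p_4,p_6\}$ if $e\in L$, and the two edges entering this set otherwise. This covers each interior edge once, together with
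$$\{uv,\ v_ev^*,\ s'_es_e,\ u^*u_e\}\ \text{ if }e\in L,\qquad \{vv_e,\ v^*s'_e,\ s_eu^*,\ u_eu\}\ \text{ if }e\notin L.$$

*Stage 2.* For $u\in V(Y)$, consider the complete bipartite graph with $A=\{u,u^*\}$ and $B=\{u_e:e\ni u\}$. Its uncovered edges are $uu_e$ for $e\in L$ and $u^*u_e$ for $e\notin L$. They have degree $b(u)$ at $u$, degree $d_Y(u)-b(u)$ at $u^*$, and degree 1 at each $u_e$. One selector for each $u$ covers them.

*Stage 3.* Consider all edges $s_es'_e$, $s_eg_j$ and $s'_eg'_j$. They form a bipartite graph in which $A$ consists of the $s_e$ and $g'_j$, and $B$ of the $s'_e$ and $g_j$. Write $L=\{e_1,\dots,e_m\}$. Cover $s_es'_e$ for $e\notin L$, and $s_{e_j}g_j$ and $s'_{e_j}g'_j$ for $j\in[m]$. This is a perfect matching, so one selector suffices.

*Stage 4.* The edges that remain are $s_eu^*$ and $s'_ev^*$ for $e=uv\in L$, and $s_eg_j$ and $s'_eg'_j$ for $e\ne e_j$. They lie in the bipartite subgraph of $P_1$ in which $A$ consists of the $u^*,g_j,g'_j$, and $B$ of the $s_e,s'_e$. They have degree $b(u)$ at $u^*$, degree $e(Y)-1$ at each $g_j$ and $g'_j$, and degree $m$ at every vertex of $B$. A final selector covers them.

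Let $P$ be the union of $P_1$ and the graphs supplied by Lemma 3.2. We have constructed a selector for $(Y,b)$, and it remains to show that $P$ is tame.

The roots are independent in $P$. After them, list the following classes, and declare each *linked* to the earlier classes shown.

| Class | Linked earlier classes |
|---|---|
| $T_1$, consisting of all $u^*,g_j,g'_j$ | none |
| $T_2$, consisting of all $s_e$ | $T_1$ |
| $T_3$, consisting of all $s'_e$ | $T_1,T_2$ |
| $U_u=\{u_e:e\ni u\}$ | $\{u\},T_1$ |
| $\{z_e\}$, for $e=uv$ | $\{u\},U_v,T_3$ |
| $\{z'_e\}$, for $e=uv$ | $\{u\},T_1,T_3$ |

Every edge of $P_1$ joins linked classes, and each class has at most $3\le k+1$ linked earlier classes.

In each application of Lemma 3.2, the set $A\cup B$ meets at most four classes. Among these are two linked non-root classes $Z_1,Z_2$ such that $Z_1$ is linked to every class meeting $B$, and $Z_2$ to every class meeting $A$. In Stage 1, take the classes of the ends of an edge of the quadrilateral that contains no root. In Stages 2, 3 and 4, take $(Z_1,Z_2)=(T_1,U_u)$, $(T_2,T_3)$ and $(T_1,T_2)$ respectively.

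Add $N_1$ to $Z_1$ and $N_2$ to $Z_2$. All edges among the classes listed so far still join linked classes. Append $N_3,\dots,N_k$ as new classes. Then $N_j$ sends edges to at most $4+(j-3)\le k+1$ earlier classes, so $P$ is tame.

The size bound holds because there are only finitely many choices of $(H,w)$ and of $(Y,b)$ with $|V(Y)|$ given. ∎

# 4. The absorber

Call a graph $X$ on $[n]$ *$\lambda$-fillable* if there is a family $\mathcal T$ of triangles of $K_n$ such that

- every subgraph of $X$ with all degrees even is a sum modulo 2 of members of $\mathcal T$;
- every vertex lies in at most $\lambda n$ members of $X\cup\mathcal T$.

The triangles are only for bookkeeping, and need not lie in the host graph. The aim of this section is to prove the following.

**Theorem 4.1.** *There is $C=C(k,\Delta)$ such that the following holds whenever $1/n\ll\lambda\ll\varepsilon,1/k,1/\Delta$. Let $G$ be a graph on $[n]$ of minimum degree at least $(\frac{k}{k+1}+\varepsilon)n$. Let $X\subseteq G$ be $\lambda$-fillable and let $L_0\subseteq X$. Then $(X,\partial L_0)$ has a selector on $[n]$ with $P\subseteq G\setminus X$, in which every row has at most $C$ vertices and every vertex lies in at most $\lambda^{1/3}n$ rows.*

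## 4.1 Finding an integral solution

We first show that the graphs we shall use are fillable, by pushing any even subgraph down to a path.

**Lemma 4.2.** *Let $1/n\ll\rho\ll1$ and $h=\lfloor\rho n\rfloor$. Let $R$ be a graph on $[n]$ with $\Delta(R)\le\rho^2n$. If every edge $uv$ of $X$ lies in $R$ or satisfies $|u-v|\le h$, then $X$ is $20\rho$-fillable.*

*Proof.* Let $E$ consist of all pairs at distance at most $h$, and all pairs $\{u+jh,v\}$ with $uv\in R$, $j\ge0$ and $u+jh<v$. Then $X\subseteq E$ and
$$\Delta(E)\le2h+2(n/h+1)\rho^2n\le5\rho n.$$
For each $uv\in E$ with $v\ge u+2$, put $\{u,u',v\}$ in $\mathcal T$, where $u'=u+h$ if $v-u>h$, and $u'=u+1$ otherwise. The other two sides of this triangle lie in $E$ and are shorter than $uv$.

Given a subgraph of $X$ with even degrees, repeatedly add modulo 2 the triangle of a longest edge. We reach a subgraph of the path $1,2,\dots,n$ with even degrees, which must be empty. A vertex $x$ lies only in triangles arising from pairs that contain $x$, $x-1$ or $x-h$, so it lies in at most $15\rho n$ of them. ∎

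Now let $X$ be $\lambda$-fillable, with family $\mathcal T$. Call the members of $X\cup\mathcal T$ *nodes*, and regard them as sets of two or three vertices. We join nodes by directed *links* $\ell$, each labelled by a vector $\tau_\ell$.

- For each pair $f$, join the nodes containing $f$ by a directed path. These *$f$-links* have label $\mathbf 1_f$.
- For each vertex $v$, put the multigraph of Lemma 2.4 on the nodes containing $v$. These *$v$-links* have label $2\cdot\mathbf 1_{\{v\}}$.

Each node meets at most $6+3C_0$ links. The next lemma splits the global condition $\partial z=0$ into one bounded condition at each node.

**Lemma 4.3.** *Let $z\in\{-1,0,1\}^X$ satisfy $\partial z=0$, and set $z(\sigma)=0$ for $\sigma\in\mathcal T$. There are values $x_\ell\in\{0,1\}$ such that every node $\sigma$ satisfies*
$$z(\sigma)\mathbf 1_\sigma+\sum_{\ell\text{ leaving }\sigma}x_\ell\tau_\ell-\sum_{\ell\text{ entering }\sigma}x_\ell\tau_\ell=0.\tag{4.1}$$

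*Proof.* The support of $z$ has even degrees, so it is the sum modulo 2 of some $\mathcal T'\subseteq\mathcal T$. Call a node *active* if it belongs to $\mathcal T'$ or to the support of $z$. Every pair $f$ lies in an even number of active nodes. Give an $f$-link value 1 exactly when an odd number of active nodes precede it on its path. Then a node containing $f$ meets an odd number of $f$-links of value 1 if and only if it is active.

Let $y_\sigma$ be the left side of (4.1), with all $v$-links given value 0 for now. This vector is supported on $\sigma$, and its entries have absolute value at most 4. They are also even. If $\sigma$ is an edge, this is because $z(\sigma)$ is odd exactly when $\sigma$ is active. If $\sigma$ is a triangle, each of its vertices lies in two of its sides, and these contribute with the same parity.

The links cancel in the sum over all nodes, so $\sum_\sigma y_\sigma=\partial z=0$. For each vertex $v$ we may therefore apply Lemma 2.4 to the function $\sigma\mapsto y_\sigma(v)/2$ on the nodes containing $v$. Giving value 1 to the resulting $v$-links yields (4.1). ∎

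## 4.2 Building and using the absorber

*Proof of Theorem 4.1.* We represent each link $\ell$ by a graph $Q_\ell\subseteq G\setminus X$. For a $uv$-link this is a path $uaa'v$. For a $v$-link it is a triangle $vaa'$, and we put $u=v$. In both cases write
$$Q_\ell^1=\{ua,a'v\},\qquad Q^0_\ell=\{aa'\},$$
so that $\partial Q_\ell^1-\partial Q^0_\ell=\tau_\ell$. The graphs $Q_\ell$ will be edge-disjoint.

For a node $\sigma$, let $Y_\sigma$ be the union of the $Q_\ell$ over the links at $\sigma$, together with the edge $\sigma$ if $\sigma\in X$. Given $L\subseteq X$ and values $x_\ell\in\{0,1\}$, define
$$Y_\sigma(L,x)=(L\cap\{\sigma\})\ \cup\bigcup_{\ell\text{ leaving }\sigma}Q_\ell^{x_\ell}\ \cup\bigcup_{\ell\text{ entering }\sigma}Q_\ell^{1-x_\ell}.$$
As $\sigma$ varies, these graphs partition $L\cup\bigcup_\ell Q_\ell$. Put $b_\sigma=\partial Y_\sigma(L_0,0)$, and take a selector for $(Y_\sigma,b_\sigma)$ from Lemma 3.3, with graph $P_\sigma$.

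We embed all the $Q_\ell$, and then all the $P_\sigma$, edge-disjointly in $G\setminus X$. These graphs are tame, with roots $\{u,v\}$ and $V(Y_\sigma)$ respectively. For a suitable $C=C(k,\Delta)$, there are at most $C\lambda n^2$ of them, each has at most $C$ vertices, and each selector has at most $C$ rows.

Call a vertex *full* once it has been used as a non-root $\sqrt\lambda n$ times, and do not use it as a non-root again. At most $C^2\sqrt\lambda n$ vertices are ever full. A vertex is a root at most $C\lambda n$ times through belonging to nodes, and twice more for each use as a non-root of some $Q_\ell$. So it lies in at most $4\sqrt\lambda n$ of the embedded graphs. Hence $X$ and the used edges together have maximum degree at most $5C\sqrt\lambda n$.

Any $k+1$ vertices have at least $(k+1)\varepsilon n$ common neighbours in $G$. At every step, at least $\varepsilon n$ of these are not full and are joined to them by unused edges outside $X$. Lemma 2.3 therefore supplies each embedding in turn.

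Let $P$ be the union of the embedded graphs, and take all rows of all the selectors. Each vertex lies in at most $4C\sqrt\lambda n\le\lambda^{1/3}n$ rows.

Suppose that $L\subseteq X$ and $\partial L=\partial L_0$. Apply Lemma 4.3 to $z=\mathbf 1_L-\mathbf 1_{L_0}$. The left side of (4.1) equals $\partial Y_\sigma(L,x)-b_\sigma$, so $\partial Y_\sigma(L,x)=b_\sigma$ for every $\sigma$. Set the rows at $\sigma$ to decompose $P_\sigma\cup Y_\sigma(L,x)$. Together they decompose $P\cup L$. ∎

# 5. The covering process

## 5.1 Extending small pieces

Let $P_3$ denote the path on three vertices. An admissible $n$-vertex graph $F$ has *type $P_3$* if it is 2-regular and at least $n/2$ of its vertices lie in cycles of length at least 4. For a connected regular graph $H$ with at most $\Delta$ vertices, $F$ has *type $H$* if at least $\kappa n$ of its components are copies of $H$. Here $\kappa=\kappa(\Delta)>0$ is small enough that every admissible graph has a type. The number of types is bounded in terms of $\Delta$.

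Put $c=1/(100k^2)$. A graph $\Gamma$ on $[n]$ is *$(h,\mu)$-good* if every interval $I\subseteq[n]$ with $|I|\ge ch$ satisfies the following.

- **(G1)** Every set of at most $k+1$ vertices has at least $\mu n$ common neighbours in $I$.
- **(G2)** If $|I|\le h$, then $\Gamma[I]$ has minimum degree at least $\frac{k}{k+1}|I|$.

**Lemma 5.1.** *Let $1/n\ll\beta\ll\mu,1/k,1/\Delta$ and $\mu n\le h\le n$. Let $\Gamma$ be $(h,\mu)$-good, and let $F$ be an admissible $n$-vertex graph of type $H$. Let $\mathcal Q$ be a family of at most $\beta n$ vertex-disjoint copies of $H$ in $K_n$; if $H=P_3$, single edges are also allowed. Then some copy of $F$ on $[n]$ contains every member of $\mathcal Q$ and has all its other edges in $\Gamma$.*

*Proof.* Call a set $U$ *ample* if it lies in an interval $I$ with $ch\le|I|\le h$ and $|I\setminus U|\le17c|I|$. By (G2), the minimum degree of $\Gamma[U]$ is then at least
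$$\Big(\frac{k}{k+1}-17c\Big)|I|\ge\Big(1-\frac1k+c\Big)|U|.$$
So Theorem 2.2 and Ore's theorem both apply to $\Gamma[U]$.

*Step 1: placing the pieces.* We embed a small set $S\subseteq V(F)$. If $H\ne P_3$, let $S$ consist of $|\mathcal Q|$ components isomorphic to $H$, and map them to the members of $\mathcal Q$.

If $H=P_3$, cut each cycle of length at least 4 into segments of between 4 and 7 consecutive vertices. This gives at least $n/14$ segments. List them cycle by cycle, in cyclic order, and let $S$ be the union of the first $|\mathcal Q|$ of them. Map the first two or three vertices of each of these segments to a member of $\mathcal Q$. Embed the rest of $S$ greedily using (G1); each vertex has at most two embedded neighbours.

Call a component of $F-S$ an *arc* if it is not a component of $F$. An arc is a path, and at present there is at most one.

*Step 2: forming blocks.* While $F-S$ has a cycle with more than $h/4$ vertices, move one of its vertices to $S$. While it has an arc with more than $h/2$ vertices, move a middle vertex of that arc to $S$. Each move increases the number of arcs with at least $h/8$ vertices, so there are at most $8n/h$ moves. The moved vertices are isolated in $F[S]$, and we map them to arbitrary free vertices. Now $|S|\le8\Delta\beta n$.

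Make each arc a *block*. Group the other components of $F-S$ greedily into blocks with between $h/8$ and $h/2$ vertices, allowing one smaller block at the end. Thus at most one arc and one other block have fewer than $h/8$ vertices, and some block has at least $h/8$. Call a block *tiny* if it has fewer than $ch$ vertices.

*Step 3: tiny blocks.* We embed these in $I_0=[\lceil h/16\rceil]$. If there is a tiny arc, embed its ends in $I_0$ using (G1), and then its interior vertices in order. This is possible because, by (G2), any two vertices of $I_0$ have at least $|I_0|/3>ch+|S|$ common neighbours in $I_0$. The free part of $I_0$ is now ample, so Theorem 2.2 embeds the other tiny block if there is one.

*Step 4: the other blocks.* List these starting with one that has at least $h/8$ vertices. To each block $B$ in turn, allocate the set $U$ of the first $|V(B)|$ free vertices of $[n]$.

For the first block take $I=[\max U]$. Then $|I|\ge h/8$ and $|I\setminus U|\le2ch+|S|$. For any later block, the smallest interval $I$ containing $U$ is disjoint from $I_0$, so $|I\setminus U|\le|S|$. In both cases $U$ is ample. If $B$ is a union of components of $F$, Theorem 2.2 embeds it in $\Gamma[U]$.

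Suppose that $B$ is an arc. The interval $I\setminus I_0$ has at least $ch$ vertices, and all but at most $|S|$ of them lie in $U$. By (G1), we can choose distinct images in $U$ for the two ends of $B$, adjacent to the images of their neighbours in $S$. Join them by a Hamilton path of $\Gamma[U]$. ∎

**Corollary 5.2.** *With the same constants, let $\Gamma$ be $(h,\mu)$-good, let $F$ be an admissible $n$-vertex graph, and let $M$ be a matching in $K_n$ with at most $\beta n$ edges. Then some copy of $F$ contains $M$ and has all its other edges in $\Gamma$.*

*Proof.* Let $F$ have type $H$. If $H=P_3$, this is Lemma 5.1. Otherwise choose an edge $uv$ of $H$ and a proper $k$-colouring in which $u,v$ have colours $1,2$. Delete the edge $uv$, and make $u,v$ the roots. The colour classes, with the roots removed, show that this graph is tame, since there are at most $k+2$ classes in all.

By (G1) and Lemma 2.3, we can extend the edges of $M$ one at a time to vertex-disjoint copies of $H$, using edges of $\Gamma$. At most $\Delta\beta n$ vertices have to be avoided at each step. Now apply Lemma 5.1. ∎

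## 5.2 Proof of the main result

*Proof of Theorem 1.4.* Choose constants
$$1/n\ll\nu\ll\zeta,\beta\ll\mu\ll\rho\ll\varepsilon,1/k,1/\Delta,$$
and put $h=\lfloor\rho n\rfloor$ and $\lambda=20\rho$.

*Step 1: the reserve.* Identify $V(G)$ with $[n]$ by a uniformly random bijection. Give the edges of $G$ independent uniform labels in $[0,1]$. Let $R$ consist of the edges with label at most $\rho^2/2$, and $X'\subseteq R$ of those with label at most $\zeta$. Put
$$X=R\cup\{uv\in G:|u-v|\le h\},\qquad L_0=X\setminus X'.$$

Every set of at most $k+1$ vertices has at least $(k+1)\varepsilon n$ common neighbours in $G$. By Chernoff bounds for the binomial and hypergeometric distributions, we may fix an outcome with the following properties.

- $\Delta(R)\le\rho^2n$, and all degrees of $X'$ are $\zeta d\pm n^{2/3}$.
- If $N$ is the common neighbourhood in $G$ of at most $k+1$ vertices and $I$ is an interval, then $|N\cap I|=|N||I|/n\pm n^{2/3}$.
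- Every set of at most $k+1$ vertices has at least $2\mu n$ common $R$-neighbours in every interval with at least $ch$ vertices.

Since $X[I]=G[I]$ whenever $|I|\le h$, it follows that

**(a)** deleting any graph of maximum degree at most $c\varepsilon n/2$ from $G$ leaves an $(n,c\varepsilon)$-good graph;

**(b)** deleting any graph of maximum degree at most $2\zeta n$ from $X$ leaves an $(h,\mu)$-good graph.

By Lemma 4.2, $X$ is $\lambda$-fillable.

*Step 2: the absorber.* Put $t_0=\lfloor\lambda^{1/6}n\rfloor$. As $t\ge d/\Delta$ and there are boundedly many types, we may assume that $F_1,\dots,F_{t_0}$ have a common type $H$. Let $w$ be the middle vertex if $H=P_3$, and any vertex of $H$ otherwise. In both cases the degree of $w$ in $H$ equals the degree of $F_1,\dots,F_{t_0}$.

Apply Theorem 4.1, and set the rows to decompose $P\cup L_0$. There are at most $\lambda^{1/3}n^2$ rows, and $P$ has maximum degree at most $\Delta\lambda^{1/3}n$.

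Distribute the rows greedily among $t_0$ groups, so that each group consists of at most $3\lambda^{1/6}n$ vertex-disjoint rows. This is possible because a row meets at most $C\lambda^{1/3}n$ other rows, and at most $\lambda^{1/6}n/2$ groups ever contain $2\lambda^{1/6}n$ rows or more.

Each group contains at most $3C\lambda^{1/6}n$ copies of $H$. For $i=1,\dots,t_0$, extend the $i$th group to a copy of $F_i$, with the new edges avoiding $X$, $P$ and the earlier copies. The edges to be avoided have maximum degree at most $3\Delta\lambda^{1/6}n$, so (a) and Lemma 5.1 apply, with $(n,c\varepsilon)$ in place of $(h,\mu)$.

Let $A^*$ be the union of these copies. It is regular, and $A^*\cap X=L_0$. Resetting the rows preserves the isomorphism type of each copy, so

**(c)** if $L\subseteq X$ and $\partial L=\partial L_0$, then $(A^*\setminus X)\cup L$ decomposes into $F_1,\dots,F_{t_0}$.

*Step 3: the approximate decomposition.* Let
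$$G'=G\setminus(A^*\cup X)=(G\setminus A^*)\setminus X'.$$
The degrees of $G'$ are at least $(\delta_k+\varepsilon/2)n$ and differ by at most $2n^{2/3}$. Choose a maximal subfamily of the unused $F_i$ with at most $(1-\nu)e(G')$ edges in total, and pack it into $G'$ by Theorem 2.1. Let $L^*$ be the uncovered part of $G'$.

By maximality, $e(L^*)\le\nu e(G')+\Delta n$. As the packed graphs are regular, the degrees of $L^*$ still differ by at most $2n^{2/3}$. Hence $\Delta(L^*)\le2\nu n$.

*Step 4: covering the leave.* The graph $L^*\cup X'$ is obtained from $G$ by removing regular spanning graphs. It is therefore regular, of some degree $d'$ with $\zeta n/2\le d'\le2\zeta n$. The degrees of the remaining $F_i$ sum to $d'$, so their number $t'$ is at least $\zeta n/(2\Delta)$.

By Vizing's theorem, $L^*$ can be partitioned into $t'$ matchings. Exchanging edges along alternating paths makes their sizes differ by at most one. Each then has at most $e(L^*)/t'+1\le\beta n$ edges.

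Assign one matching to each remaining $F_i$. Embed these graphs one at a time, so that each contains its matching and otherwise uses edges of $X$ not yet used in this step. In particular, they may use edges of $L_0$. The edges used in this step have maximum degree at most $d'\le2\zeta n$, so (b) and Corollary 5.2 always apply.

These copies decompose a $d'$-regular graph $L^*\cup X''$ with $X''\subseteq X$.

*Step 5: absorbing.* Both $L^*\cup X'$ and $L^*\cup X''$ are $d'$-regular, and $L^*$ is disjoint from $X$. So $\partial X''=\partial X'$, and hence $\partial(X\setminus X'')=\partial L_0$. By (c), the graph $(A^*\setminus X)\cup(X\setminus X'')$ decomposes into $F_1,\dots,F_{t_0}$. Together with the copies from Steps 3 and 4, this decomposes $G$. ∎

# 6. The thresholds and concluding remarks

## 6.1 Clique factors and 2-factors

Let $G$ be regular, and let $\widehat G$ be obtained by replacing each vertex by an independent set of size $k(k-1)$ and each edge by a complete bipartite graph. Then $\widehat G$ is regular, with the same ratio of degree to order. Its order is divisible by $k$ and its degree by $k-1$.

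A $K_k$-decomposition of $\widehat G$ projects to a fractional $K_k$-decomposition of $G$. Haxell and Rödl [13] proved that the fractional and integral $K_k$-packing numbers of an $n$-vertex graph differ by $o(n^2)$. This gives the following.

**Fact 6.1.** *If $\widehat G$ has a $K_k$-decomposition, then $G$ has edge-disjoint copies of $K_k$ covering all but $o(n^2)$ edges.*

*Proof of Theorem 1.3.* We recall the standard construction showing that $\delta_k\ge k/(k+1)$. Take a complete $(k-1)$-partite graph with equal parts, and add an $a$-regular graph inside each part. The degree is $d=\frac{k-2}{k-1}n+a$. Every $K_k$ uses an edge inside a part, so a packing covers at most a $\binom k2a/d$ proportion of the edges. This proportion increases strictly with $d/n$, and equals 1 at $d/n=k/(k+1)$. The bound follows.

Theorem 1.4 now gives the decomposition. Conversely, suppose the statement held with some $\delta<\delta_k$ in place of $\delta_k$. Applying it to $\widehat G$ and using Fact 6.1 would contradict the definition of $\delta_k$. ∎

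*Proof of Theorem 1.2.* Delcourt and Postle [9] proved that every sufficiently large $N$-vertex graph with minimum degree at least $3N/4$, even degrees, and number of edges divisible by 3 has a triangle decomposition. With $k=3$, this applies to $\widehat G$ for every large regular graph $G$ of degree at least $3n/4$. Fact 6.1 and the construction above give $\delta_3=3/4$.

Every 2-regular graph is $(3,3)$-admissible, and every bipartite one is $(2,3)$-admissible. As $\delta_2=1/2$, both (1) and (2) follow from Theorem 1.4. By Theorem 1.3, triangle factors show that $3/4$ is best possible.

For $2/3$ we use a regular version of a known parity obstruction to $C_4$-decompositions (see [1, 18]). Let $m$ be a large multiple of 4, and take disjoint sets $V_1,V_2,V_3$ of size $m$. Put $(m-2)$-regular graphs inside $V_1$ and $V_3$, and $(m-2)$-regular bipartite graphs between $V_2$ and each of $V_1,V_3$. The number of edges inside $V_1$ is even.

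Choose distinct $u_i,v_i\in V_i$ for $i=1,2,3$ such that $u_1v_1,u_2u_3,v_2v_3$ are edges and $u_1u_2,v_1v_2,u_3v_3$ are not. Replace the first three pairs by the last three. The resulting graph has $n=3m$ vertices, is regular of even degree $2n/3-4$, and has an odd number of edges inside $V_1$.

Since $V_2$ is independent and separates $V_1$ from $V_3$, every 4-cycle has an even number of edges inside $V_1$. So the graph does not decompose into $C_4$-factors, although $4\mid n$. ∎

## 6.2 Concluding remarks

Our degree conditions contain the term $\varepsilon n$, as Conjecture 1.1 does. It would be interesting to know whether degree $3n/4$ suffices in Theorem 1.2(1). Theorem 1.3 identifies the threshold for $K_k$-factors with $\delta_k$, but does not determine its numerical value for $k\ge4$.

The absorber of Theorem 4.1 works for any $k$-colourable graph $H$ of bounded order. The restriction to cycles and bounded components comes from Section 5.1. It is natural to ask whether Theorem 1.4 holds for all regular $k$-colourable graphs of bounded degree and sublinear bandwidth, which would be an exact counterpart of Theorem 2.1.
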